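\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\ep{\varepsilon}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\D{\mathbb D}
\def\pa{\partial}
\def\B{\mathcal B}
\def\E{\mathcal E}
\def\Sol{\mathcal S}

\begin{document}

\title[The Weyl remainder of a fractal planar domain]{A two-sided estimate for the Weyl remainder of a fractal planar domain derived from a deformation of the conformal density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Dirichlet counting function $N_\Omega(\lambda)$ of a planar domain $\Omega$ that is simply connected, or finitely connected without punctures. Assume that the inner $t$-neighborhood of the boundary has area comparable with $t^{2-d}$, where $1<d<2$. We prove that $|\Omega|\lambda/4\pi-N_\Omega(\lambda)$ lies between two positive multiples of $\lambda^{d/2}$ for every large $\lambda$. This settles the weak Weyl--Berry conjecture for such domains; no self-similarity is required. The proof deforms the domain into a multi-sheet domain of smaller area that has at least as many low eigenvalues. We also extend the recent P\'olya inequality of Tang and Wang to multi-sheet domains.
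\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^2=\C$ be a domain of finite area $|\Omega|$, with no regularity assumed of its boundary. The Dirichlet Laplacian of $\Omega$ has a discrete spectrum $0<\lambda_1\le\lambda_2\le\dots$. The {\it counting function} and the {\it Weyl remainder} are
$$
N_\Omega(\lambda)=\#\{j\mid\lambda_j\le\lambda\},\qquad E_\Omega(\lambda)=\frac{|\Omega|}{4\pi}\lambda-N_\Omega(\lambda).
$$
Weyl's law says that $E_\Omega(\lambda)=o(\lambda)$. Berry \cite{Be} predicted that, for a fractal boundary, the order of the remainder is governed by the dimension of the boundary. The appropriate dimension is that of Minkowski \cite{BC,La}. It is defined through the functions
$$
\delta(x)=\delta_\Omega(x)={\rm dist}(x,\C\setminus\Omega),\qquad \mu_\Omega(t)=\big|\{x\in\Omega\mid\delta(x)<t\}\big|.
$$
We write $f\asymp g$ if $f/g$ lies between two positive constants. The {\it weak Weyl--Berry conjecture} (see \cite{CS}) asks whether the condition
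\begin{equation}
\mu_\Omega(t)\asymp t^{2-d}\quad\mbox{as}\quad t\to0,\qquad 1<d<2, \label{1.1}
\end{equation}
implies
\begin{equation}
E_\Omega(\lambda)\asymp\lambda^{d/2}\quad\mbox{as}\quad\lambda\to\infty. \label{1.2}
\end{equation}
Some further hypothesis is necessary, because deleting a discrete set of points changes $\mu_\Omega$ and does not change the spectrum. Let $h_\Omega$ be the infimum of the diameters of the components of $\C\setminus\Omega$. Then $h_\Omega=\infty$ for a simply connected domain, and $h_\Omega>0$ for a finitely connected domain without punctures.

Our main result is as follows.

\begin{theorem}\label{Th1.1}
Let $\Omega$ be a planar domain of finite area with $h_\Omega>0$. Assume that, for some $A\ge1$ and $0<\beta<1$,
\begin{equation}
\mu_\Omega(st)\le As^\beta\mu_\Omega(t)\qquad(s\ge1,\ t>0). \label{1.3}
\end{equation}
Then there are positive constants $c,C,C_0$, depending only on $A$ and $\beta$, such that
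\begin{equation}
c\,\lambda\,\mu_\Omega(\lambda^{-1/2})\le E_\Omega(\lambda)\le C\,\lambda\,\mu_\Omega(\lambda^{-1/2}) \label{1.4}
\end{equation}
for every $\lambda>C_0h_\Omega^{-2}$. In particular, \eqref{1.1} implies \eqref{1.2}. For a simply connected domain, \eqref{1.4} holds for all $\lambda>0$.
\end{theorem}

The upper bound is known, see Lapidus \cite{La}; the new statement is the lower bound. Brossard and Carmona \cite{BC} obtained two-sided estimates for the heat trace. These average over $\lambda$ and give no lower bound at an individual $\lambda$. The one-dimensional conjecture was proved by Lapidus and Pomerance \cite{LP1}. In the plane, the coefficient of $\lambda^{d/2}$ is not determined by the Minkowski content \cite{LP2} and may oscillate \cite{FV,LV}. To our knowledge, \eqref{1.2} was previously established only for special constructions such as those of \cite{CS,FV,LV}. Even the sign of the remainder of a general simply connected domain was unknown until Tang and Wang \cite{TW} proved P\'olya's inequality $E_\Omega>0$; see also \cite{Ba}. Theorem \ref{Th1.1} determines the order of the defect in that inequality. It applies, for instance, to the Koch snowflake, with $d=\log4/\log3$.

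\begin{corollary}\label{C1.2}
Let $\Omega$ be a planar domain of finite area with $h_\Omega>0$.

{\rm(1)} Under condition \eqref{1.1}, $\lambda_j-4\pi j/|\Omega|\asymp j^{d/2}$ as $j\to\infty$.

{\rm(2)} If $\log\mu_\Omega(t)/\log t\to2-d$ as $t\to0$, where $1<d\le2$, then $E_\Omega(\lambda)=\lambda^{d/2+o(1)}$ as $\lambda\to\infty$.
\end{corollary}

Both statements come from an inequality that makes no assumption on $\mu_\Omega$. It says that the part of $\Omega$ lying much closer to the boundary than one wavelength is largely lost to the eigenvalue count.

\begin{theorem}\label{Th1.3}
Let $0<\beta,\gamma<1$ and $K=2/(1-\beta)$. There are $C,r_0>0$, depending only on $\beta$ and $\gamma$, with the following property. Let $\Omega$ be a domain of finite area, let $\lambda>0$, and put
$$
Z=\lambda\sup_{s\ge1}s^{-\beta}\mu_\Omega(s\lambda^{-1/2}).
$$
Then $E_\Omega(\lambda)\le CZ$. If $0<r\le r_0$ and $\lambda^{1/2}h_\Omega\ge3r^{-K}$, then
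\begin{equation}
4\pi E_\Omega(\lambda)\ge\frac12\lambda\,\mu_\Omega(r\lambda^{-1/2})-r^{1-\gamma}Z. \label{1.5}
\end{equation}
\end{theorem}

Our starting point is the approach of Jollivet and Sharafutdinov \cite{JS} to the Steklov zeta function. They describe a domain by a conformal density, admit multi-sheet domains, and find a deformation of the density that has a definite effect on the spectrum. We look for such a deformation for the Dirichlet counting function. Here a density is a function $|g|^2$ with $g$ holomorphic. The metric $|g|^2|dz|^2$ is that of a multi-sheet domain, possibly with branch points.

A bounded open set $G\subset\C$ is called {\it admissible} if all its components are simply connected or, equivalently, if its complement in the Riemann sphere is connected. The notations $N_G,\delta_G,\mu_G$ keep their meaning for such sets.

\begin{theorem}\label{Th1.4}
Given $K\ge1$ and $0<\gamma<1$, the following holds for all sufficiently small $r>0$. For every admissible set $G$ of diameter at most $r^{-K}$, there exist an admissible set $G'\subset G$ and a bounded holomorphic function $g$ on $G'$ such that

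{\rm(1)} $\int|\nabla u|^2\le\int|g|^2u^2$ on a subspace of $H^1_0(G')$ of dimension $N_G(1)$;

{\rm(2)} $\int_{G'}|g|^2\le(1+r^{K+1})|G|-\frac12\mu_G(r)+r^{1-\gamma}\mu_G(1)$.
\end{theorem}

The set $G'$ is obtained by deleting almost all of the layer $\{\delta<r\}$. Cutting off places where eigenfunctions are small is a familiar device in shape optimization \cite{Bu}. However, it raises the eigenvalues, and an arbitrarily small rise may push a whole cluster of them over the threshold. We compensate for the rise by adding holomorphic peak functions to the density. They cost much less area than the deletion saves.

Section 2 contains estimates near the boundary, and Section 3 contains P\'olya's inequality for densities. In Section 4 the other results are deduced from Theorem \ref{Th1.4}, which is proved in Section 5.

\section{Solutions of the Helmholtz equation near the boundary}

\subsection{Basic estimates}
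In this section $G$ is admissible, $\delta=\delta_G$, and $c,C$ are absolute positive constants. Functions in $H_0^1(G)$ are real and are extended by zero. We write $\|u\|_U$ for the norm in $L^2(U)$, and
$$
q(u,w)=\int(\nabla u\cdot\nabla w-uw),\qquad q(u)=q(u,u).
$$
For a bounded Lipschitz function $\phi$,
\begin{equation}
q(\phi u)=q(u,\phi^2u)+\int|\nabla\phi|^2u^2. \label{2.1}
\end{equation}
We use Ancona's form of the Hardy inequality \cite{An}:
\begin{equation}
\int_G\frac{u^2}{\delta^2}\le16\int_G|\nabla u|^2\qquad(u\in H^1_0(G)). \label{2.2}
\end{equation}
Let $W$ be the space of $w\in H^1_0(G)$ vanishing almost everywhere on $\{\delta\ge1/8\}$, and let
$$
\Sol=\{u\in H^1_0(G)\mid q(u,w)=0\ \mbox{for all}\ w\in W\}.
$$
Elements of $\Sol$ solve $\Delta u+u=0$ in the layer $\{0<\delta<1/8\}$. If $u\in\Sol$ and $\phi$ vanishes on $\{\delta\ge1/8\}$, then \eqref{2.1} gives
\begin{equation}
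\int|\nabla(\phi u)|^2=\int(|\nabla\phi|^2+\phi^2)u^2. \label{2.3}
\end{equation}

Fix $a=1/50$. A {\it box} is a closed square $S$ of the lattice of mesh $a$ that meets $\pa G$. The concentric square of side $ta$ is denoted by $tS$. Observe that $\delta<1/8$ on $6S$.

\begin{lemma}\label{L2.1}
{\rm(1)} There is a subspace $X\subset\Sol$ of dimension $N_G(1)$ on which $q\le0$.

{\rm(2)} If $u\in\Sol$, $p\in G$ and $B(p,t)\subset6S$ for a box $S$, then
\begin{equation}
|u(p)|\le Ct^{-2}\int_{B(p,t)}|u|\le Ct^{-1}\|u\|_{B(p,t)}. \label{2.4}
\end{equation}

{\rm(3)} If $u\in\Sol$ and $p\in G\cap3S$, then $|u(p)|\le C\delta(p)^{1/8}\|u\|_{6S}$.
\end{lemma}

\begin{proof}
(1) By \eqref{2.2}, $q$ is coercive on $W$. For $u$ in the span of the first $N_G(1)$ eigenfunctions, let $\hat u$ minimize $q$ over $u+W$. Then $\hat u\in\Sol$ and $q(\hat u)\le q(u)\le0$. The map $u\mapsto\hat u$ is linear. It is injective, since $\hat u=0$ implies $u\in W$ and hence $u=0$.

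(2) Test the equation with $\varphi u(u^2+\tau^2)^{-1/2}$, where $\varphi\ge0$ is smooth and supported in $6S$, and let $\tau\to0$. This gives $-\Delta|u|\le|u|$ in the interior of $6S$. Hence $e^{x_3}|u(x_1,x_2)|$ is subharmonic in three variables, and \eqref{2.4} follows from the mean value inequality.

(3) We argue as in \cite{Da}. By \eqref{2.2} and \eqref{2.3}, $\int_{5S}u^2\delta^{-2}\le C\|u\|_{6S}^2$. Take a cutoff $\zeta$ equal to 1 on $4S$ and to 0 outside $5S$, and put $\phi=\zeta\max(\delta,\tau)^{-1/8}$. The same two formulas give
$$
\int\frac{\phi^2u^2}{\delta^2}\le\frac12\int\frac{\phi^2u^2}{\delta^2}+C\int_{5S}\delta^{-1/4}u^2 .
$$
Letting $\tau\to0$, we get $\int_{4S}u^2\delta^{-9/4}\le C\|u\|_{6S}^2$. Now apply \eqref{2.4} with $t=\delta(p)/8$.
\end{proof}

\subsection{Approximation by a space of small dimension}
Let $u$ be an $H^1$-function on a square of side $\sigma$, with mean value $\bar u$. Then $\|u-\bar u\|\le\sigma\pi^{-1}\|\nabla u\|$. If $u$ vanishes on a fraction $\theta$ of the square, it follows that
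\begin{equation}
\|u\|^2\le(1+\theta^{-1})\sigma^2\pi^{-2}\|\nabla u\|^2. \label{2.5}
\end{equation}
The next lemma uses an iteration known from \cite{BH}.

\begin{lemma}\label{L2.2}
Let $\Sigma_0\subset\dots\subset\Sigma_m$ be finite unions of squares of a lattice of mesh $\sigma$. Let $u$ be an $H^1$-function that vanishes outside a measurable set $U$ and satisfies
\begin{equation}
\|\nabla u\|_{\Sigma_j}^2\le\frac2{9\sigma^2}\|u\|^2_{\Sigma_{j+1}}\qquad(0\le j<m). \label{2.6}
\end{equation}
Assume that $u$ has zero mean on every square of $\Sigma_m$ at least half of which belongs to $U$. (These are at most $2\sigma^{-2}|U\cap\Sigma_m|$ linear conditions.) Then $\|u\|_{\Sigma_0}\le2^{-m}\|u\|_{\Sigma_m}$.
\end{lemma}

\begin{proof}
On every square, either $\bar u=0$ or \eqref{2.5} applies with $\theta=1/2$. Hence $\|u\|_{\Sigma_j}\le\sigma\|\nabla u\|_{\Sigma_j}\le\frac12\|u\|_{\Sigma_{j+1}}$.
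\end{proof}

\begin{corollary}\label{C2.3}
Let $X\subset\Sol$ be finite-dimensional, let $S$ be a box, and let $m\ge1$. There is a subspace $Y_S$ of $X|_{6S}$ such that every $u\in X$ can be written on $6S$ as $u=y+u'$, where
\begin{equation}
y\in Y_S,\qquad\|y\|_{6S}\le\|u\|_{6S},\qquad\|u'\|_{4S}\le2^{-m}\|u\|_{6S}. \label{2.7}
\end{equation}
Moreover, $\dim Y_S\le Cm^2|G\cap6S|$.
\end{corollary}

\begin{proof}
Put $\sigma=a/(3m)$ and $\Sigma_j=(4+2j/m)S$. Formula \eqref{2.3} with $\phi=(1-{\rm dist}(\cdot,\Sigma_j)/3\sigma)_+$ gives \eqref{2.6}. Let $Y_S$ be the $L^2(6S)$-orthogonal complement in $X|_{6S}$ of the subspace defined by the conditions of Lemma \ref{L2.2} with $U=G$.
\end{proof}

\subsection{An $L^1$-estimate in a thin layer}
The following estimate has the same order $r^2$ however long the boundary is. Its proof uses the truncation method of \cite{BG}.

\begin{lemma}\label{L2.4}
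Let $y_1,\dots,y_n\in\Sol$ and $v=(\sum y_\alpha^2)^{1/2}$. Let $0\le\eta\le1$ be a Lipschitz function vanishing outside $3S$. Let $T,\E\ge1$ be such that $v\le T$ on $G\cap\{\eta>0\}$ and $\int(|\nabla\eta|^2+\eta^2)\le\E$. Then, for $0<r<1/2$,
$$
\int_{\{\eta=1,\ \delta<5r\}}v\le Cr^2\,T\E\log(T/r).
$$
\end{lemma}

\begin{proof}
Write $y=(y_1,\dots,y_n)$. By \eqref{2.3}, $\|\nabla(\eta y)\|^2\le T^2\E$, so $\|\eta\nabla y\|\le2T\E^{1/2}$. For $0<\tau\le T$ put $v_\tau=\min(v,\tau)$ and $\tilde y=y\min(1,\tau/v)$. Since $|\nabla v|\le|\nabla y|$, we have $\sum\nabla y_\alpha\cdot\nabla\tilde y_\alpha\ge|\nabla v_\tau|^2$ almost everywhere. The equality $\sum q(y_\alpha,\eta^2\tilde y_\alpha)=0$ therefore gives
$$
\int\eta^2|\nabla v_\tau|^2\le2\tau\|\nabla\eta\|\,\|\eta\nabla y\|+\tau T\int\eta^2\le5\tau T\E .
$$
Applying \eqref{2.2} to $\eta v_\tau$, we obtain $\int\eta^2v_\tau^2\delta^{-2}\le C\tau T\E$. Hence the integral of $v$ over the set $\{\eta=1,\ \delta<5r,\ \tau/2<v\le\tau\}$ is at most $Cr^2T\E$. Sum this over those $\tau=2^{-j}T$ that are at least $r^2$. The set where $v\le r^2$ contributes at most $r^2$.
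\end{proof}

\section{The P\'olya inequality for a holomorphic density}

\begin{theorem}\label{Th3.1}
Let $g$ be a bounded holomorphic function on an admissible set $G$. If $\int|\nabla u|^2\le\int|g|^2|u|^2$ on a finite-dimensional subspace $X\subset H^1_0(G)$, then
$$
\dim X\le\frac1{4\pi}\int_G|g|^2.
$$
\end{theorem}

For $g$ the derivative of a univalent function, this inequality is due to Tang and Wang \cite{TW}. The use of a shift operator and of its unitary transport along the boundary is their idea. Their proof approximates eigenfunctions by Herglotz waves, which is not possible on a general multi-sheet domain. We use instead a finite shift and an $L^2$-estimate in the manner of H\"ormander, with a boundary condition of Atiyah--Patodi--Singer type.

\begin{proof}
We complexify $X$. Multiply $g$ by a number slightly greater than 1, and approximate $X$ by a space of test functions on which the inequality is strict. The negative index of a form is additive over components, so we may assume $G$ connected. Map $G$ conformally onto a disk and pass to a slightly smaller concentric disk. It now suffices to consider the following situation: $G=\D$ is the unit disk, $g\not\equiv0$ is holomorphic near $\overline\D$, $X\subset C^\infty_c(\D)$, and
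\begin{equation}
\|gu\|\ge\theta\|\nabla u\|\quad(u\in X)\qquad\mbox{with some}\ \theta>1. \label{3.1}
\end{equation}

Let $f'=g$. Choose $n$ so large that $\phi=|f|^2/(8n)$ satisfies $e^{\max\phi}<\theta$. Define the $n\times n$ matrix $J$ by $Je_j=\sqrt{n-j}\,e_{j+1}$ for $j<n$ and $Je_n=0$. Then $[J^*,J]=nP_1-I$, where $P_1$ is the projection onto $e_1$. Put
$$
\Phi=\frac g{2\sqrt n}J+(\pa\phi)I,\qquad D=\pa-\Phi,\qquad\bar D=\bar\pa+\Phi^*,
$$
where $\pa=\pa/\pa z$. We compute
$$
[D,\bar D]=\pa\Phi^*+\bar\pa\Phi+[\Phi^*,\Phi]=\tfrac14|g|^2P_1.
$$
Integration by parts gives, for $\psi\in H^1(\D,\C^n)$,
\begin{equation}
\|D\psi\|^2=\|\bar D\psi\|^2+\frac14\|g\psi_1\|^2+\frac12\int_0^{2\pi}\langle L\psi,\psi\rangle\,dt . \label{3.2}
\end{equation}
Here $z=e^{it}$, $L=-i\,d/dt-H$, and $H=z\Phi+\bar z\Phi^*$ is Hermitian. For a non-smooth $\psi$, the last term is understood as a pairing of $H^{-1/2}$ and $H^{1/2}$.

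Let $Y$ be the unitary solution of $Y'=iHY$, $Y(0)=I$. Write $Y(2\pi)=U_0e^{-2\pi i\Theta}U_0^{-1}$, where $U_0$ is unitary and $\Theta$ is diagonal with entries in $[0,1)$. Then $U(t)=Y(t)U_0e^{it\Theta}$ is a smooth unitary loop and
\begin{equation}
U^{-1}LU=-i\,d/dt+\Theta. \label{3.3}
\end{equation}
Since ${\rm tr}\,H$ is $n$ times the normal derivative of $\phi$, the winding number of $\det U$ is
\begin{equation}
\kappa=\frac n{2\pi}\int_\D\Delta\phi+{\rm tr}\,\Theta<\frac1{4\pi}\int_\D|g|^2+n. \label{3.4}
\end{equation}

Let $H_{<0}$ and $H_{\le0}$ be the subspaces of $H^{1/2}(\pa\D,\C^n)$ with negative and non-positive frequencies. Let $P$ be the projection onto $H_{<0}$, and consider
$$
\mathcal T:H^1(\D,\C^n)\to L^2(\D,\C^n)\oplus H_{<0},\qquad\mathcal T\psi=\big(D\psi,\,PU^{-1}\psi|_{\pa\D}\big).
$$
Replacing $D$ by $\pa$ is a compact perturbation. The operator $\pa:H^1\to L^2$ is onto, and the trace identifies its kernel with $H_{\le0}$. So $\mathcal T$ is Fredholm, with the same index as $PU^{-1}:H_{\le0}\to H_{<0}$. By the Gohberg--Krein formula for Toeplitz operators \cite{GK}, this index is $n-\kappa$.

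If $PU^{-1}\psi|_{\pa\D}=0$, the last term in \eqref{3.2} is non-negative by \eqref{3.3}. Thus $\mathcal T\psi=0$ implies $\psi_1=0$ and $\bar D\psi=0$. The successive components of the latter equation give $\psi_2=\dots=\psi_n=0$. So $\mathcal T$ is injective, and its range has codimension $\kappa-n$.

Suppose that $\dim X>\kappa-n$. Then $\mathcal T\psi=(\frac12ge^\phi u\,e_1,0)$ for some $\psi$ and some $0\ne u\in X$. By \eqref{3.2}, $\|g\psi_1\|\le e^{\max\phi}\|gu\|$. The first component of the equation reads $\pa(e^{-\phi}\psi_1)=\frac12gu$. Since $\pa\bar g=0$ and $\|\pa\bar u\|=\frac12\|\nabla u\|$, we get
$$
\frac12\|gu\|^2=-\int\bar g\,e^{-\phi}\psi_1\,\pa\bar u\le\frac12e^{\max\phi}\|gu\|\,\|\nabla u\| .
$$
This contradicts \eqref{3.1}. Hence $\dim X\le\kappa-n$, and \eqref{3.4} finishes the proof.
\end{proof}

\section{Proof of Theorems \ref{Th1.3} and \ref{Th1.1}}

In this section Theorem \ref{Th1.4} is taken for granted. We first show that $\Omega$ can be cut into pieces of controlled size at little cost.

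\subsection{The cost of a cut}
Let $Q$ be an open square whose side is a positive integer, and let $G=\Omega\cap Q$. Let $V$ be the closure in $H^1(Q)$ of the restrictions of functions from $C_c^\infty(\Omega)$. Let $N^*_Q$ be the maximal dimension of a subspace of $V$ on which $q\le0$, the integrals being taken over $Q$. Put $\Sigma=\{x\in Q\mid{\rm dist}(x,\pa Q)<a\}$.

\begin{lemma}\label{L4.1}
For every $m\ge1$, with an absolute constant $C$,
$$
N_Q^*\le N_G(1+C4^{-m})+Cm^2|G\cap\Sigma|.
$$
\end{lemma}

\begin{proof}
Tile $Q$ by squares of side $2a$ and apply \eqref{2.5} with $\theta=1/4$. This shows that $q$ is coercive on the space of $w\in V$ vanishing outside $\Sigma$. As in Lemma \ref{L2.1}(1), we obtain a subspace of $V$ of dimension $N_Q^*$ on which $q(u)\le0$ and $q(u,w)=0$ for all such $w$.

Put $\sigma=a/(6m)$, and let $\Sigma_j$ be the frame of width $a/2+3j\sigma$ along $\pa Q$. Then \eqref{2.1} gives \eqref{2.6}. By Lemma \ref{L2.2}, $\|u\|_{\Sigma_0}\le2^{-m}\|u\|_Q$ on a subspace of codimension at most $Cm^2|G\cap\Sigma|$. Take a cutoff $0\le\chi\le1$ that is compactly supported in $Q$, equals 1 outside $\Sigma_0$, and has $|\nabla\chi|\le C$. For $u$ in the last subspace, $\chi u\in H^1_0(G)$ and $\|\chi u\|\ge\frac12\|u\|$. By \eqref{2.1},
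$$
q(\chi u)=q(u)+\int|\nabla\chi|^2u^2\le C4^{-m}\|\chi u\|^2 .
$$
The min-max principle gives the statement.
\end{proof}

\subsection{Proof of Theorem \ref{Th1.3}}
After a dilation we may assume $\lambda=1$. Then $\mu_\Omega(t)\le Zt^\beta$ for $t\ge1$.

Let $R$ be a positive integer. The area of the part of $\Omega\cap\{\delta<3R\}$ within distance 1 of the lines of a lattice of mesh $R$ has mean at most $4\mu_\Omega(3R)/R$ over translations of the lattice. Fix a translation for which
\begin{equation}
\mbox{this area is at most}\quad12ZR^{\beta-1}. \label{4.1}
\end{equation}
Consider the associated dyadic squares of sides $\ell=2^jR$, $j\ge0$. Let $\mathcal W$ be the family of maximal squares whose distance from $\C\setminus\Omega$ is at least 1. A square of $\mathcal W$ with side $\ell$ lies in $\{\delta<4\ell\}$, so there are at most $4Z\ell^{\beta-2}$ of them. Both the Dirichlet and the Neumann Laplacian of such a square have $\ell^2/4\pi+O(\ell)$ eigenvalues not exceeding 1. The sum of these errors over $\mathcal W$ is $O(ZR^{\beta-1})$.

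Let $\mathcal Q$ be the family of the remaining open squares of side $R$, and put $G_Q=\Omega\cap Q$ for $Q\in\mathcal Q$. These sets lie in $\{\delta<3R\}$ and cover $\Omega\cap\{\delta<1\}$ up to a null set. Together with \eqref{4.1}, this gives, for $r<1$,
\begin{equation}
\sum_{\mathcal Q}|G_Q|\le3ZR^\beta,\qquad\sum_{\mathcal Q}\mu_{G_Q}(1)\le13Z,\qquad\sum_{\mathcal Q}\mu_{G_Q}(r)\ge\mu_\Omega(r). \label{4.2}
\end{equation}
For $R=1$, Dirichlet bracketing over $\mathcal W$ yields $E_\Omega(1)\le CZ$.

For the lower bound, take $R=\lceil r^{-K}\rceil$ and $m=\lceil(K+2)\log_4(1/r)\rceil$. Then $R^{\beta-1}\le r^2$. Every component of $\C\setminus\Omega$ has diameter greater than that of $Q$, and therefore meets $\C\setminus Q$. Hence $G_Q$ is admissible. Neumann bracketing, Lemma \ref{L4.1} and \eqref{4.1} give
\begin{equation}
4\pi N_\Omega(1)\le\sum_{Q\in\mathcal W}|Q|+4\pi\sum_{Q\in\mathcal Q}N_{sG_Q}(1)+Cm^2r^2Z, \label{4.3}
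\end{equation}
where $s^2=1+C4^{-m}\le1+Cr^{K+2}$.

Apply Theorem \ref{Th1.4} to $sG_Q$, with $(K+1,\gamma/2,2r)$ in place of $(K,\gamma,r)$. This is allowed for small $r$, since then $s\le2$ and the diameter is at most $6r^{-K}$. Theorem \ref{Th3.1} now gives
$$
4\pi N_{sG_Q}(1)\le(1+Cr^{K+2})|G_Q|-\tfrac12\mu_{G_Q}(r)+Cr^{1-\gamma/2}\mu_{G_Q}(1).
$$
Substituting this into \eqref{4.3} and using \eqref{4.2}, we obtain
$$
4\pi N_\Omega(1)\le|\Omega|-\tfrac12\mu_\Omega(r)+C(m^2r^2+r^{1-\gamma/2})Z .
$$
For small $r$ this implies \eqref{1.5}. \hfill$\Box$

\subsection{Proof of Theorem \ref{Th1.1} and Corollary \ref{C1.2}}
Put $t=\lambda^{-1/2}$. By \eqref{1.3}, $Z\le A\lambda\mu_\Omega(t)$ and $\mu_\Omega(rt)\ge A^{-1}r^\beta\mu_\Omega(t)$. The first inequality gives the upper bound in \eqref{1.4}. With $\gamma=(1-\beta)/2$, inequality \eqref{1.5} becomes
$$
4\pi E_\Omega(\lambda)\ge\Big(\frac{r^\beta}{2A}-Ar^{(1+\beta)/2}\Big)\lambda\mu_\Omega(t).
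$$
Fix $r\le r_0$ for which the bracket is positive, and put $C_0=9r^{-2K}$. This proves \eqref{1.4}. Under \eqref{1.1} we have $\mu_\Omega(t)\asymp\min(t,1)^{2-d}$ for all $t>0$, so \eqref{1.3} holds with $\beta=2-d$.

For statement (1) of the corollary, use the lower bound in \eqref{1.2} at $\lambda=\lambda_j$ and the upper bound as $\lambda\uparrow\lambda_j$. For statement (2), choose $2-d<\beta<1$ and $\gamma<d-1$. Then $Z\le\lambda^{d/2+o(1)}$, which gives the upper bound. Put $r=\lambda^{-\tau}$ with $0<\tau<1/(2K)$. For large $\lambda$, \eqref{1.5} applies and its first term dominates the second. Hence $E_\Omega(\lambda)\ge\lambda^{d/2-\tau(2-d)+o(1)}$, and $\tau$ is arbitrarily small. \hfill$\Box$

\section{Proof of Theorem \ref{Th1.4}}

In this section $c$ and $C$ may depend on $K$ and $\gamma$, and $r$ is sufficiently small in terms of $K$ and $\gamma$. We put
$$
\ep=r^{K+2},\qquad m=\lceil16\log_2(1/\ep)\rceil,\qquad\rho=r^{\gamma/5},\qquad T=r^{-1/2}.
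$$
Fix an integer $M\ge3$, depending only on $K$ and $\gamma$, such that $\rho^{M-1}\le\ep^{12}$.

Let $X$ be the space from Lemma \ref{L2.1}(1), and let $Y_S$ be the spaces from Corollary \ref{C2.3}. A box $S$ is called {\it active} if $Y_S\ne0$. The squares $6S$ have bounded overlap and lie in $\{\delta<1\}$. Hence there are at most $Cm^2\mu_G(1)$ active boxes. The number of all boxes is at most $Cr^{-2K}$. Put
$$
n_0=3+\max_S(\dim Y_S)^2\le Cm^4.
$$

\subsection{Holomorphic peak functions}

\begin{lemma}\label{L5.1}
There is a constant $\Lambda$ with the following property. Let $\ell\le\rho$, and let the points $p_1,\dots,p_{n_0}\in G\cap3S$ satisfy
\begin{equation}
\ell/2<\delta(p_j)\le\ell,\qquad|p_i-p_j|\ge\Lambda\ell\quad(i\ne j). \label{5.1}
\end{equation}
Given fewer than $n_0$ linear functionals on the space of bounded holomorphic functions on $G$, there exist a function $f$ annihilated by them and a point $p\in\{p_1,\dots,p_{n_0}\}$ such that
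\begin{equation}
\int|f|^2u^2\ge r\,u(p)^2\qquad(u\in X), \label{5.2}
\end{equation}
\begin{equation}
\int_G|f|^2\le Cn_0r,\qquad\sup_G|f|\le C\sqrt r/\ell,\qquad\sup_{G\setminus4S}|f|\le\ep^{11}. \label{5.3}
\end{equation}
\end{lemma}

\begin{proof}
For $p\in G$, let $b$ be a nearest boundary point. On the component of $G$ containing $p$, take the branch of $\omega(z)=\sqrt{(z-b)/(p-b)}$ with $\omega(p)=1$. Its image contains the disk $|\omega-1|<2/5$, and therefore omits the disk $|\omega+1|<2/5$. So $|1+\omega|\ge c(1+|\omega|)$. Put $\phi_p=(2/(1+\omega))^{2M}$ on this component and $\phi_p=0$ on the others. Then
$$
\phi_p(p)=1,\qquad|\phi_p(z)|\le C\big(1+|z-p|/\delta(p)\big)^{-M}.
$$
By \eqref{5.1}, $\sum_j|\phi_{p_j}|\le C$ on $G$. If $\Lambda$ is large, then also $\sum_{j\ne i}|\phi_{p_j}(p_i)|\le1/2$ for every $i$.

Some non-trivial combination $f_0=\sum c_j\phi_{p_j}$ is annihilated by the functionals. Normalize it so that $\max|c_j|=|c_i|=1$, and put $p=p_i$. Then $|f_0|\le C$ and $|f_0(p)|\ge1/2$. By Cauchy's estimate, $|f_0|\ge1/4$ on a disk $B(p,c\ell)$. By \eqref{2.4}, the function $f=C'\sqrt r\,\ell^{-1}f_0$ satisfies \eqref{5.2} for a suitable constant $C'$. Finally, $\int|f_0|^2\le C\int|f_0|\le Cn_0\ell^2$, and $|f|\le Cn_0\ell^{M-1}\le\ep^{11}$ outside $4S$.
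\end{proof}

\subsection{Construction of the density}
We construct a holomorphic function $F$ and, for each box $S$, a finite list $\mathcal P_S$ of points of $G\cap3S$. At the start, $F=0$ and the lists are empty. At any stage we define on $Y_S$ the positive definite form
$$
\B_S(y)=\ep\|y\|_{6S}^2+r\sum_{p\in\mathcal P_S}y(p)^2 .
$$
For a $\B_S$-orthonormal basis $\{y_\alpha\}$ of $Y_S$, put
$$
v_S(x)^2=\sum_\alpha y_\alpha(x)^2=\max_{\B_S(y)=1}y(x)^2 ,
$$
with $v_S=0$ if $S$ is not active. A point $p\in G\cap3S$ is called {\it high for $S$} if $\delta(p)\le\rho$ and $v_S(p)>T$. By Lemma \ref{L2.1}(3), $v_S(p)\le C\ep^{-1/2}\delta(p)^{1/8}$. Hence
\begin{equation}
\delta(p)\ge\ep^5\quad\mbox{for every high point}\ p. \label{5.4}
\end{equation}

One step of the construction is as follows. Suppose that, for some box $S$ and some $\ell=2^{-j}\rho$ with $j\ge0$, there are $n_0$ high points satisfying \eqref{5.1}. Apply Lemma \ref{L5.1} to these points and to the conditions
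\begin{equation}
\int_Gf=0,\qquad\int_G\bar Ff=0,\qquad\int_{4S}(1+\bar F)f\,y_\alpha y_\beta=0\quad\mbox{for all}\ \alpha,\beta. \label{5.5}
\end{equation}
Replace $F$ by $F+f$, and append the point $p$ to $\mathcal P_S$. We repeat this as long as possible.

\begin{lemma}\label{L5.2}
The construction stops after at most $Cm^3$ steps in each active box. The resulting function $F$ is bounded and satisfies
\begin{equation}
\int_GF=0,\qquad\int_G|F|^2\le Crm^9\mu_G(1), \label{5.6}
\end{equation}
\begin{equation}
\int|1+F|^2u^2\ge(1-\ep)\|u\|^2+r\sum_S\sum_{p\in\mathcal P_S}u(p)^2\qquad(u\in X). \label{5.7}
\end{equation}
\end{lemma}

\begin{proof}
Let $n=\dim Y_S\le Cm^2$, and compute $\det\B_S$ in an $L^2(6S)$-orthonormal basis. A step in $S$ multiplies the determinant by $1+r\,v_S(p)^2>2$. By \eqref{2.4}, after $k$ such steps $\B_S(y)\le(1+Ck)\|y\|_{6S}^2$. Thus $2^k\ep^n\le(1+Ck)^n$, which gives $k\le Cm^3$. In particular, the total number of steps is at most $\ep^{-2}$.

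By the first two conditions in \eqref{5.5}, the added functions have zero integral and are mutually orthogonal. So \eqref{5.6} follows from \eqref{5.3}.

By \eqref{5.3} and \eqref{5.4}, every added function satisfies $|f|\le\ep^{-5}$. Hence $|1+F|\le2\ep^{-7}$ at every stage. Consider one step, and decompose $u\in X$ as in \eqref{2.7}. Then $\int_{4S}|u^2-y^2|\le2^{1-m}\|u\|^2$. The third condition in \eqref{5.5} and the last bound in \eqref{5.3} give
$$
2\Big|\int(1+\bar F)f\,u^2\Big|\le4\ep^{-7}\big(2^{1-m}\ep^{-5}+\ep^{11}\big)\|u\|^2\le\ep^3\|u\|^2 .
$$
Together with \eqref{5.2}, this shows that
$$
\int|1+F+f|^2u^2\ge\int|1+F|^2u^2+r\,u(p)^2-\ep^3\|u\|^2 .
$$
Summation over the steps gives \eqref{5.7}.
\end{proof}

\subsection{Choice of the disks to be deleted}
From now on, $F$, $\B_S$ and $v_S$ are those of the final stage. Let $\{b_i\}$ be a maximal $r$-separated subset of $\pa G$. The disks $B(b_i,2r)$ cover $G\cap\{\delta<r\}$, and the sets $B_i=G\cap B(b_i,5r)$ have bounded overlap. Assign each $i$ to one box $S$ containing $b_i$, and put
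$$
s_i=\sup_{G\cap B(b_i,4r)}v_S .
$$

\begin{lemma}\label{L5.3}
The indices can be divided into good and bad ones so that

{\rm(1)} $\int_{B_i}|F|^2\le r^2$ for every good $i$;

{\rm(2)} for every box, the sum of $s_i^2$ over its good indices is at most $1/240$;

{\rm(3)} the number of bad indices is at most $Cr^{-1}\rho^{-4}m^9\mu_G(1)$.
\end{lemma}

\begin{proof}
By \eqref{5.6}, at most $Cr^{-1}m^9\mu_G(1)$ indices violate (1). Declare them bad. In a box that is not active, all $s_i$ vanish. So let $S$ be active.

By \eqref{5.4}, the high points for $S$ fall into at most $Cm$ classes $\{\ell/2<\delta\le\ell\}$, where $\ell=2^{-j}\rho$. Since the construction has stopped, each class is covered by fewer than $n_0$ disks of radius $\Lambda\ell$. A maximal $\ell/8$-separated subset of a class therefore has at most $Cn_0$ points. Consequently, all high points are covered by at most $Cm^5$ disks $B(p,\delta(p)/4)$.

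Let $\eta$ be the minimum of the following cutoffs with values in $[0,1]$:
\begin{itemize}
\item one equal to 1 on $2S$ and to 0 outside $3S$, with gradient at most $C$;
\item one equal to 1 on $\{\delta\le\rho/2\}$ and to 0 on $\{\delta\ge\rho\}$, with gradient at most $2/\rho$;
\item for each covering disk, one equal to 0 on $B(p,\delta(p)/4)$ and to 1 outside $B(p,\delta(p)/2)$, with gradient at most $4/\delta(p)$.
\end{itemize}
Then $v_S\le T$ on $G\cap\{\eta>0\}$, and
$$
\int(|\nabla\eta|^2+\eta^2)\le C(\rho^{-2}+m^5)\le C\rho^{-2}.
$$

Consider the indices assigned to $S$. If $\eta$ is not identically 1 on $B_i$, then $B_i$ meets one of the disks $B(p,\delta(p)/2)$. In that case $\delta(p)\le10r$, so this disk meets a bounded number of the sets $B_i$. There are thus at most $Cm^5$ such indices, and we declare them bad.

Inequality \eqref{2.4}, applied to linear combinations of the $y_\alpha$, gives $s_i\le Cr^{-2}\int_{B_i}v_S$. By Lemma \ref{L2.4}, the sum over the remaining indices satisfies
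$$
\sum s_i\le A_0:=CmT\rho^{-2}.
$$
Declare $i$ bad also if $s_i>(240A_0)^{-1}$. There are at most $240A_0^2\le Cm^2r^{-1}\rho^{-4}$ such indices, and the others satisfy (2). Multiplying by the number of active boxes, we obtain (3).
\end{proof}

\subsection{Final step}
Put
$$
G'=G\setminus\bigcup_{i\ {\rm good}}\overline{B(b_i,2r)} .
$$
Each deleted disk meets the complement of $G$, so $G'$ is admissible. Let $\chi$ be the minimum, over good $i$, of the radial cutoffs that equal 0 on $B(b_i,3r)$, equal 1 outside $B(b_i,4r)$, and have gradient at most $1/r$. If there are no good indices, put $\chi=1$. For $u\in X$ we have $\chi u\in H^1_0(G')$. Set
$$
I_1=\int|\nabla\chi|^2u^2,\qquad I_2=\int(1-\chi^2)|1+F|^2u^2 .
$$
Since $(1-\chi^2)u\in W$, formula \eqref{2.1} gives $q(\chi u)=q(u)+I_1\le I_1$. Therefore
\begin{equation}
\int|\nabla(\chi u)|^2\le\|u\|^2+I_1. \label{5.8}
\end{equation}
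By Lemma \ref{L5.3}(1),
$$
I_1+I_2\le60\sum_{i\ {\rm good}}\ \sup_{G\cap B(b_i,4r)}u^2 .
$$

Fix a box $S$ and write $u=y+u'$ as in \eqref{2.7}. By \eqref{2.4}, $|u'|\le C2^{-m}\|u\|_{6S}$ on $G\cap3S$. Hence, for $i$ assigned to $S$,
$$
\sup_{G\cap B(b_i,4r)}u^2\le2s_i^2\B_S(y)+C4^{-m}\|u\|_{6S}^2,
$$
and also
$$
\B_S(y)\le2r\sum_{p\in\mathcal P_S}u(p)^2+C\ep\|u\|_{6S}^2 .
$$
At most $Cr^{-2}$ indices are assigned to $S$, and $r^{-2}4^{-m}\le\ep$. Using Lemma \ref{L5.3}(2) and summing over the boxes, we arrive at
$$
I_1+I_2\le r\sum_S\sum_{p\in\mathcal P_S}u(p)^2+C\ep\|u\|^2 .
$$
The sum on the right is exactly the gain in \eqref{5.7}. Thus, for some constant $C_1$,
$$
\int|1+F|^2(\chi u)^2=\int|1+F|^2u^2-I_2\ge(1-C_1\ep)\big(\|u\|^2+I_1\big).
$$
In particular, the map $u\mapsto\chi u$ is injective on $X$. In view of \eqref{5.8}, statement (1) of the theorem holds with the space $\chi X$ and with
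$$
g=(1-C_1\ep)^{-1/2}(1+F).
$$

It remains to estimate the area. By Lemma \ref{L5.3}(3),
$$
|G\setminus G'|\ge\mu_G(r)-Cr\rho^{-4}m^9\mu_G(1).
$$
Using \eqref{5.6} and the inequality $|1+F|^2\ge\frac12-|F|^2$ on $G\setminus G'$, we get
$$
\int_{G'}|1+F|^2\le|G|+2\int_G|F|^2-\frac12|G\setminus G'|\le|G|-\frac12\mu_G(r)+r^{1-\gamma}\mu_G(1).
$$
The last step uses that $C\rho^{-4}m^9=Cr^{-4\gamma/5}m^9\le r^{-\gamma}$ for small $r$. The right-hand side is at most $2|G|$, so the factor $(1-C_1\ep)^{-1}$ adds at most $r^{K+1}|G|$. This proves statement (2). \hfill$\Box$

\section{Concluding remarks}

The condition $d>1$ enters twice. It makes the cuts of Section 4 much shorter than the boundary measured at the scale of a wavelength. It also makes the saved area, of order $r^{2-d}$, larger than the cost $r^{1-\gamma}$ of the deformation. For a Lipschitz boundary, \eqref{1.5} gives no positive lower bound at large $\lambda$.

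For a finitely connected domain without punctures that satisfies \eqref{1.3}, Theorem \ref{Th1.1} yields P\'olya's inequality for all large $\lambda$. We do not obtain it for every $\lambda$. The full conjecture for multiply connected domains is known for annuli \cite{FLPS} and remains open in general. For a related reason, our method does not cover domains with holes at all scales: Theorem \ref{Th3.1} requires the pieces to be simply connected.

We have not treated the Neumann problem. Lemmas \ref{L2.1} and \ref{L2.4} rest on the vanishing of eigenfunctions at the boundary, so a different deformation would be needed. In higher dimensions there is no counterpart of Theorem \ref{Th3.1} at our disposal.

\end{document}
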